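\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{problem}{Problem}
\newtheorem*{example}{Example}
\newcommand{\bn}{\bar\nabla}
\newcommand{\XX}{\mathbb X}
\newcommand{\LL}{\mathcal L}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Horoconvex hypersurfaces in rank one symmetric spaces]
{Contraction of Horoconvex Hypersurfaces to Round Points in Rank One Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed horoconvex hypersurface in a complex, quaternionic or octonionic hyperbolic space shrinks to a round point under the mean curvature flow. No bound on its size or on the ratios of its principal curvatures is required, and an example shows that the convexity threshold is optimal. The convergence theorem also holds for the flows by $\sigma_k^{1/k}$, $1\le k\le n$, and by all convex curvature functions of degree one.
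\end{abstract}

\maketitle

\section{Introduction}

A basic question about curvature flows is how much convexity forces a closed hypersurface to become round as it contracts. Let $M$ be a closed connected manifold of dimension $n\ge2$, and let $X_0$ be an immersion of $M$ into a Riemannian manifold of dimension $n+1$. We consider the flow
\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=-F(\la_1,\dots,\la_n)\,\nu,\qquad X(\cdot,0)=X_0 .
\end{equation}
Here $\nu$ is the outer unit normal of $M_t=X(M,t)$, and $\la_1\le\dots\le\la_n$ are the eigenvalues of its second fundamental form $h$. Put $H=\sum_i\la_i$. Up to a change of the unit of time, $F=H/n$ gives the mean curvature flow. The following conditions on the speed will be used.
\begin{enumerate}
\item[(F1)] $F$ is smooth and symmetric on $\Gamma_+=(0,\infty)^n$, and $F_i=\partial F/\partial\la_i>0$.
\item[(F2)] The function $(y_1,\dots,y_n)\mapsto F(e^{y_1},\dots,e^{y_n})$ is convex.
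\item[(F3)] $F$ is homogeneous of degree one, $F(1,\dots,1)=1$, and $F$ is either convex or concave.
\end{enumerate}
Every convex function satisfying (F1) satisfies (F2). After normalization, all three conditions hold for the roots $\sigma_k^{1/k}$ of the elementary symmetric functions and for the power means $(\sum_i\la_i^p)^{1/p}$, $p>0$.

We say that $M_t$ \emph{converges to a round point} if the maximal existence time $T$ is finite, $M_t$ shrinks to a point $o$, and $(2(T-t))^{-1/2}\exp_o^{-1}(M_t)$ converges smoothly to the unit sphere as $t\to T$.

In Euclidean space, strict convexity is enough. This was proved by Huisken \cite{H84} for the mean curvature, by Chow \cite{Chow} for the $n$-th root of the Gauss curvature, and by Andrews \cite{A94,A07} in the following generality.

\begin{theorem}\label{euclid}
Let $F$ satisfy \textup{(F1)} and \textup{(F3)}. If $F$ is concave, assume that $1/F(\la_1^{-1},\dots,\la_n^{-1})$ is concave as well. Then every closed strictly convex hypersurface of $\mathbb R^{n+1}$ converges to a round point under \eqref{flow}.
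\end{theorem}

Negative ambient curvature works against convexity. Let $\XX^{n+1}$ be a rank one symmetric space of noncompact type, that is, a real, complex or quaternionic hyperbolic space or the octonionic hyperbolic plane. We normalize the maximum of its sectional curvature to be $-1$. The minimum is then $-4$, except in the real case. For these spaces, Huisken's theorem on general Riemannian manifolds \cite{H86} gives the following.

\begin{theorem}\label{huisken}
If a closed strictly convex hypersurface of $\XX^{n+1}$ satisfies $Hh>4ng$, then it converges to a round point under the mean curvature flow.
\end{theorem}

With a specially chosen fully nonlinear speed, Andrews \cite{A94R} obtained convergence under the condition $h>2g$. Both hypotheses restrict the size of the hypersurface. They fail even for large geodesic spheres, on which $\la_1$ is close to $1$ and $H<2n$. Convergence theorems in rank one symmetric spaces under quadratic pinching of $|h|^2$ against $H^2$ are due to Pipoli--Sinestrari \cite{PS} and Koike--Mizumura--Uenoyama \cite{KMU}.

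A convexity condition that allows all sizes is provided by the horospheres. For a unit vector $\nu$, set
\begin{equation}\label{U}
U=U_\nu=\big(-\bar R(\cdot,\nu)\nu\big)^{1/2}\quad\text{on }\nu^\perp .
\end{equation}
This is the second fundamental form of the horosphere with outer normal $\nu$. Its eigenvalues are $1$ and $2$, and the multiplicity of $2$ is $0$, $1$, $3$ or $7$ in the four cases. A hypersurface is \emph{horoconvex} if $h\ge U$. Every geodesic sphere is horoconvex, and so is every smooth hypersurface that bounds an intersection of geodesic balls.

In real hyperbolic space we have $U=g$, and the situation is well understood. Cabezas-Rivas and Miquel \cite{CM} showed that the volume preserving mean curvature flow preserves horoconvexity, and Andrews and Wei \cite{AW} treated nonlinear speeds. Convergence to a round point was proved by Yu \cite{Yu} for horoconvex hypersurfaces and a class of concave speeds, and by Andrews and Chen \cite{AC} for the mean curvature flow under positive Ricci curvature. See also the recent work of Luo, Wei and Zhou \cite{LWZ}. In the other rank one spaces $U$ depends on the normal, need not commute with $h$, and is not parallel, so these arguments do not apply. To our knowledge, the following problem has remained open even for the mean curvature flow in the complex hyperbolic plane.

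\begin{problem}
Does every closed horoconvex hypersurface of $\XX^{n+1}$ converge to a round point?
\end{problem}

We give an affirmative answer.

\begin{mthm}
Let $\XX^{n+1}$, $n\ge2$, be a rank one symmetric space of noncompact type, and let $F$ satisfy \textup{(F1)--(F3)}. Suppose that the closed immersed hypersurface $M_0$ satisfies
\[ h\ge U . \]
Then \eqref{flow} has a unique smooth solution on a finite maximal interval $[0,T)$. Each $M_t$ is horoconvex, and $M_t$ converges to a round point as $t\to T$.
\end{mthm}

For the mean curvature flow the threshold $U$ cannot be lowered. This is shown by the next example, which is constructed in Section 6.

\begin{example}
For every $\XX^{n+1}$, $n\ge2$, and every $\theta\in(0,1)$, there is a closed embedded hypersurface with $h\ge\theta U$ whose mean curvature flow becomes singular without shrinking to a point.
\end{example}

The main step of the proof is the preservation of horoconvexity. Instead of computing the evolution of $h-U$, we differentiate the flow twice along a unipotent one-parameter group of isometries. An inequality for Busemann functions along the orbits of this group (Lemma \ref{busemann}) turns the second derivative into a barrier for the least eigenvalue of $h-U$. The constant in that inequality is exactly what condition (F2) requires. We then derive a pinching estimate for the principal curvatures, and obtain convergence by a blow-up argument.

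\section{Notation and formulas}

We denote by $\bn$ and $\bar R$ the connection and the curvature tensor of $\XX$, and by $\nabla$ and $g$ the connection and the metric of $M_t$. We put $h(v,v')=\langle\bn_v\nu,v'\rangle$, and identify symmetric bilinear forms with self-adjoint operators. The projection onto $\nu^\perp$ is written $(\cdot)^\top$.

We use the horospherical model of $\XX$; see \cite{BTV,CDKR}, where the normalization differs by constant factors. There are Euclidean spaces $\mathfrak v$, $\mathfrak z$ and a skew-symmetric bilinear map $[\cdot,\cdot]:\mathfrak v\times\mathfrak v\to\mathfrak z$ such that the operators $J_z$ defined by $\langle J_zx,x'\rangle=\langle z,[x,x']\rangle$ satisfy $J_z^2=-|z|^2$. In particular,
\begin{equation}\label{Htype}
|(c+J_z)x|^2=(c^2+|z|^2)|x|^2,\qquad c\in\mathbb R .
\end{equation}
In the real case $\mathfrak z=0$. The space $\XX$ is $\mathfrak v\times\mathfrak z\times(0,\infty)$ with the metric
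\begin{equation}\label{metric}
\frac{|dx|^2}{a}+\frac{|dz-2[x,dx]|^2}{4a^2}+\frac{da^2}{4a^2}.
\end{equation}
For $(\xi,\zeta)\in\mathfrak v\times\mathfrak z$, the translation $(x,z,a)\mapsto(x+\xi,z+\zeta+2[\xi,x],a)$ is an isometry. These translations form a group. Its Lie algebra $\mathfrak n$ consists of the Killing fields
\begin{equation}\label{killing}
Y=(\xi,\ \zeta+2[\xi,x],\ 0).
\end{equation}
Up to additive constants, the Busemann functions of $\XX$ are $b_\infty=-\frac12\log a$ and the translates of
\begin{equation}\label{b0}
b_0=\frac12\log\frac Da,\qquad\text{where } D=q^2+|z|^2,\quad q=a+|x|^2 .
\end{equation}
Indeed, $b_0$ is the composition of $b_\infty$ with the geodesic inversion of \cite{CDKR}, whose last component is $a/D$. For every unit vector $\nu$ there is a Busemann function $b$ with $\bn b=\nu$ at the base point of $\nu$. At that point $\bn^2b(v,v)=U_\nu(v^\top,v^\top)$.

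Put $\eta=\bn b_\infty=-2a\,\partial_a$. At each point the values of the fields in $\mathfrak n$ fill $\eta^\perp$. The isometry group is transitive on unit vectors, so the coordinates can be chosen to make any given unit vector equal to $\eta$ at $(0,0,1)$.

Next we regard $F$ as a function of positive definite matrices, with derivatives $\dot F$ and $\ddot F$. In a frame that diagonalizes $h$, we have $\dot F^{ij}=F_i\delta_{ij}$ and (see \cite{A07})
\begin{equation}\label{ddF}
\ddot F(B,B)=\sum_{i,j}F_{ij}B_{ii}B_{jj}+2\sum_{i<j}\frac{F_j-F_i}{\la_j-\la_i}B_{ij}^2 .
\end{equation}
The quotients are understood as limits when $\la_i=\la_j$.

\begin{lemma}\label{speed}
If $F$ satisfies \textup{(F1)} and \textup{(F2)}, then
\begin{enumerate}
\item[(i)] $\sum_{i,j}F_{ij}y_iy_j\ge-\sum_iF_iy_i^2/\la_i$ for all $y\in\mathbb R^n$;
\item[(ii)] $2\dfrac{F_j-F_i}{\la_j-\la_i}\ge-\dfrac{2F_i}{\la_j}\ge-\dfrac{F_i}{\la_j}-\dfrac{F_j}{\la_i}$ for $i<j$;
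\item[(iii)] $\ddot F(B,B)+\sum_{i,j}F_iB_{ij}^2/\la_j\ge0$ for every symmetric matrix $B$.
\end{enumerate}
If $F$ also satisfies \textup{(F3)}, then
\begin{enumerate}
\item[(iv)] $\la_1\le F\le\la_n$, \ $\sum_iF_i\le F/\la_1$, \ and \ $\sum_iF_i\la_i^2\ge F^2$;
\item[(v)] $1/F(\la_1^{-1},\dots,\la_n^{-1})$ is concave.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) says that the function in (F2) has nonnegative Hessian. This function is convex and symmetric, so $\la_iF_i\le\la_jF_j$ whenever $\la_i\le\la_j$. This gives (ii), and (iii) follows from (i), (ii) and \eqref{ddF}.

The first two assertions of (iv) follow from monotonicity and Euler's relation. The weights $\omega_i=\la_iF_i/F$ have sum one. By (F2), for every $c>0$,
\[ c=F(c,\dots,c)\ge F+F\sum_i\omega_i(\log c-\log\la_i). \]
Taking $c=F$, we get $F\le\prod_i\la_i^{\omega_i}\le\sum_i\omega_i\la_i$, which is the third assertion. Finally, $F(\la_1^{-1},\dots,\la_n^{-1})$ is convex by (F1) and (F2). Its reciprocal is positive, is homogeneous of degree one and has convex superlevel sets, so it is concave.
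\end{proof}

By a solution of \eqref{flow} we mean a smooth strictly convex solution, except in the construction of the Example. By (F1), such a solution exists for a short time and is unique. Let $\LL=\dot F^{ij}\nabla_i\nabla_j$, and let $\nabla_t$ be the time derivative for which $g$ is parallel.

\begin{lemma}\label{evo}
Suppose that $F$ satisfies \textup{(F1)} and \textup{(F3)}. In a frame that diagonalizes $h$, we have
\begin{enumerate}
\item[(i)] $(\partial_t-\LL)F=F\sum_kF_k\big(\la_k^2-(U^2)_{kk}\big)$;
\item[(ii)] $(\nabla_t-\LL)h_{ii}=\ddot F(\nabla_ih,\nabla_ih)+\la_i\sum_kF_k\la_k^2+O\big(F+\la_i\sum_kF_k\big)$,
\end{enumerate}
where the implied constant depends only on $n$.
\end{lemma}

\begin{proof}
The variation formula for $h$ is $\nabla_th=\nabla^2F+F(h^2-U^2)$, which gives (i). Since $\bn\bar R=0$, the covariant derivative of the tensor $\bar R(\cdot,\cdot,\cdot,\nu)$ on $M_t$ in the direction $e_i$ is $O(\la_i)$. The Codazzi equation, the Ricci identity and the Gauss equation therefore yield
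\[ \nabla_i\nabla_ih_{kk}=\nabla_k\nabla_kh_{ii}+\la_i\la_k(\la_k-\la_i)+O(\la_i+\la_k). \]
Multiplying by $F_k$ and summing over $k$, we obtain (ii).
\end{proof}

\section{Preservation of horoconvexity}

In this section $F$ is only required to satisfy (F1) and (F2). For $Y\in\mathfrak n$ and a unit vector $\nu$ at any point of $\XX$, we define
\begin{equation}\label{ThetaE}
\begin{aligned}
u&=\langle Y,\nu\rangle,\\
\Theta&=U_\nu(Y^\top,Y^\top)+\langle\bn_YY,\nu\rangle+2u^2,\\
E&=U_\nu Y^\top-\bn_\nu Y-2u\,\eta^\top .
\end{aligned}
\end{equation}
Since $Y$ is a Killing field, $E$ is orthogonal to $\nu$. The inequality $\Theta\ge0$ reflects the convexity of the Kor\'anyi-type balls $\{D\le\mathrm{const}\}$. It plays the role that the condition of Ma, Trudinger and Wang \cite{MTW} plays in optimal transport. We need the following quantitative form.

\begin{lemma}\label{busemann}
If $\langle\nu,\eta\rangle\ge\frac12$, then $\Theta\ge\frac12|E|^2$. If $\nu=\eta$, then $u$, $\Theta$ and $E$ vanish.
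\end{lemma}

\begin{proof}
Let $b$ be a Busemann function with $\bn b=\nu$ at the given point. As $\bn Y$ is skew-symmetric, we have there
\[ u=Yb,\qquad\Theta=YYb+2(Yb)^2,\qquad E=\big(\bn(Yb)+2(Yb)(\bn b-\eta)\big)^\top . \]
If $\nu=\eta$, we may take $b=b_\infty$, and $Yb_\infty\equiv0$ proves the assertion. Otherwise we may assume that $b=b_0$, because the translations preserve $\eta$ and $\mathfrak n$.

Let $Y$ be given by \eqref{killing}. Put
\[ \dot q=Yq=2\langle x,\xi\rangle,\qquad\dot z=Yz=\zeta+2[\xi,x],\qquad N=(\dot q^2+|\dot z|^2)^{1/2}, \]
and $\phi=\frac12YD=q\dot q+\langle z,\dot z\rangle$. Then $Yb=\phi/D$ and $\bn\log D=2(\bn b-\eta)$. Hence
\begin{equation}\label{phi}
\Theta=\frac{Y\phi}{D}=\frac{N^2+2q|\xi|^2}{D},\qquad|E|\le\frac{|\bn\phi|}{D}.
\end{equation}
An orthonormal frame for \eqref{metric} is formed by $2a\,\partial_a$, the fields $2a\,\partial_{z_\alpha}$, and the fields $\sqrt a\,(e,2[x,e],0)$, where $e$ runs over an orthonormal basis of $\mathfrak v$. Using this frame and \eqref{Htype}, we find
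\begin{align*}
|\bn\phi|^2&=4a^2N^2+4a\,\big|(\dot q+J_{\dot z})x+(q+J_z)\xi\big|^2\\
&\le4a^2N^2+4a\big(N|x|+\sqrt D\,|\xi|\big)^2\\
&=4aqN^2+8a\sqrt D\,N|x||\xi|+4aD|\xi|^2 .
\end{align*}
Together with \eqref{phi}, this gives
\[ D\Big(\Theta-\frac12|E|^2\Big)\ge\Big(1-\frac{2aq}{D}\Big)N^2-\frac{4a}{\sqrt D}N|x||\xi|+2|x|^2|\xi|^2 . \]
Now $1-2aq/D=-2a\,\partial_ab=\langle\nu,\eta\rangle\ge\frac12$. In particular $a^2/D\le aq/D\le\frac14$. So the right hand side is at least $\frac12(N-2|x||\xi|)^2\ge0$.
\end{proof}

The next lemma uses only the invariance of \eqref{flow} under isometries.

\begin{lemma}\label{second}
Let $M_t$, $t\in[0,T']$, be a solution of \eqref{flow}. For a Killing field $Y$, put
\[ u=\langle Y,\nu\rangle,\qquad w=h(Y^\top,Y^\top)+\langle\bn_YY,\nu\rangle . \]
Then
\[ \big|(\partial_t-\LL)w-\ddot F(\nabla^2u,\nabla^2u)\big|\le C\big(|u|+|\nabla u|+|w|+|\nabla w|\big). \]
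The constant $C$ depends on the solution, and is uniform for $Y$ in a bounded set of Killing fields.
\end{lemma}

\begin{proof}
Let $f$ be a function on $M\times[0,T']$ that is small in $C^2$. The normal graphs $\exp_X(f\nu)$ solve \eqref{flow} up to reparametrization if and only if
\begin{equation}\label{graph}
\partial_tf=\mathcal G(p,t,f,\nabla f,\nabla^2f),
\end{equation}
where $\mathcal G$ is a smooth function determined by the given solution. At a point where $f=0$ and $\nabla f=0$, the graph has second fundamental form $h-\nabla^2f$ and outer normal velocity $-F(h)+\partial_tf$. Therefore
\begin{equation}\label{G}
\mathcal G(p,t,0,0,B)=F(h)-F(h-B).
\end{equation}

Let $\varphi_s$ be the flow of $Y$. For small $s$, the hypersurfaces $\varphi_{-s}(M_t)$ are the graphs of solutions $f(p,t,s)$ of \eqref{graph}, with $f=0$ at $s=0$. Fix $(p,t)$, and let $d$ be the signed distance to a small piece of $M_t$ around $p$. Set $\Xi(s,\tau)=d(\varphi_s(\exp_{X(p,t)}\tau\nu))$. We have $\Xi(0,\tau)=\tau$ and $\Xi_{ss}(0,0)=w$. Moreover $\Xi_s(0,\tau)=u$, because a Killing field has constant inner product with the velocity of a geodesic. From $\Xi(s,f)=0$ we get
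\[ \partial_sf=-u,\qquad\partial_s^2f=-w\qquad\text{at }s=0 . \]
Differentiate \eqref{graph} twice at $s=0$. By \eqref{G}, the terms in which $\mathcal G$ is differentiated only in its last argument are $-\LL w-\ddot F(\nabla^2u,\nabla^2u)$. Each remaining term is a bounded multiple of $u$, $\nabla u$, $w$ or $\nabla w$.
\end{proof}

We now prove the preservation theorem. The idea of choosing the first derivative of the test vector field so as to absorb $\ddot F$ comes from Andrews' maximum principle \cite{A07}.

\begin{theorem}\label{preserve}
Let $F$ satisfy \textup{(F1)} and \textup{(F2)}. If $M_0$ is horoconvex, then $M_t$ is horoconvex for all $t\in[0,T)$.
\end{theorem}

\begin{proof}
Fix $T'<T$. Put $S=h-U$ and $\sigma(t)=\delta e^{Kt}$, where $K$ will be chosen below and $0<\delta\le e^{-KT'}$. It suffices to show that $S+\sigma g>0$ on $[0,T']$ for all such $\delta$. The constants in this proof depend on the solution on $[0,T']$, but not on $K$ or $\delta$.

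Suppose that $S+\sigma g$ first acquires a unit null vector $v$ at $(p_0,t_0)$. Then $t_0>0$ and $Sv=-\sigma v$. Choose the horospherical coordinates so that $X(p_0,t_0)=(0,0,1)$ and $\nu=\eta$ there. Let $Y\in\mathfrak n$ be the field with value $v$ at this point. The Killing fields that can arise in this way form a bounded set.

Define $u$, $\Theta$, $E$ on $M_t$ by \eqref{ThetaE}, and $w$ as in Lemma \ref{second}. Since $\nabla u=hY^\top-\bn_\nu Y$, we have the identities
\begin{equation}\label{ident}
S(Y^\top,Y^\top)=w+2u^2-\Theta,\qquad SY^\top=\nabla u-2u\,\eta^\top-E .
\end{equation}
By Lemma \ref{busemann} and \eqref{ident},
\begin{equation}\label{atpoint}
u=0,\quad\eta^\top=0,\quad\nabla u=-\sigma v,\quad w=-\sigma\qquad\text{at }(p_0,t_0).
\end{equation}

Let $\{e_i\}$ be an orthonormal basis that diagonalizes $h$ at $(p_0,t_0)$, and put $B=\nabla^2u(p_0,t_0)$. Let $V$ be the local tangent field, independent of $t$ and linear in normal coordinates at $p_0$, with
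\[ V=0,\qquad\nabla_iV=-\frac12\sum_j\frac{B_{ij}}{\la_j}e_j\qquad\text{at }(p_0,t_0). \]
Put $Z=Y^\top+V$. Near $(p_0,t_0)$ we have $\langle\nu,\eta\rangle\ge\frac12$, so Lemma \ref{busemann} gives
\[ -\Theta-2\langle E,V\rangle\le-\tfrac12|E|^2-2\langle E,V\rangle\le2|V|^2 . \]
By \eqref{ident} it follows that $(S+\sigma g)(Z,Z)\le\Psi$, where
\[ \Psi=w+2u^2+2\langle\nabla u,V\rangle-4u\langle\eta^\top,V\rangle+(S+2g)(V,V)+\sigma|Z|^2 . \]
Thus $\Psi\ge0$ near $(p_0,t_0)$ for $t\le t_0$, and $\Psi(p_0,t_0)=0$. At this point, therefore,
\begin{equation}\label{min}
\nabla\Psi=0,\qquad(\partial_t-\LL)\Psi\le0 .
\end{equation}

We evaluate the terms of $(\partial_t-\LL)\Psi$ at $(p_0,t_0)$. Write $Q=\sum_{i,j}F_iB_{ij}^2/\la_j$. From $\nabla\Psi=0$ and \eqref{atpoint} we get $|\nabla w|\le C\sigma$. Hence Lemma \ref{second} yields
\[ (\partial_t-\LL)(w+2u^2)\ge\ddot F(B,B)-C\sigma . \]
Next,
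\[ (\partial_t-\LL)\big(2\langle\nabla u,V\rangle\big)\ge-4\sum_iF_i\langle\nabla_i\nabla u,\nabla_iV\rangle-C\sigma=2Q-C\sigma . \]
The function $u\langle\eta^\top,V\rangle$ vanishes to third order and contributes nothing. Since $U\ge g$, we have
\[ S+2g\le S+2U=2h-S\le2h+\sigma g . \]
Consequently
\[ (\partial_t-\LL)\big((S+2g)(V,V)\big)=-2\sum_iF_i\,(S+2g)(\nabla_iV,\nabla_iV)\ge-Q-C\sigma . \]
Finally, $(\partial_t-\LL)(\sigma|Z|^2)\ge(K-C)\sigma$. Adding these estimates and using Lemma \ref{speed} (iii), we obtain
\[ (\partial_t-\LL)\Psi\ge\ddot F(B,B)+Q+(K-C)\sigma\ge(K-C)\sigma . \]
For $K>C$ this contradicts \eqref{min}. Letting $\delta\to0$ proves the theorem.
\end{proof}

\section{A pinching estimate}

In this section and the next we assume the hypotheses of the Main Theorem. Theorem \ref{preserve} has the following consequence.

\begin{corollary}\label{finite}
We have $F\ge\la_1\ge1$ on $[0,T)$, and $T$ is finite.
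\end{corollary}

\begin{proof}
The first assertion follows from $h\ge U\ge g$. At a point of $M_t$ farthest from a fixed point, $\nu$ is the outward radial vector, because $h>0$. So the maximal distance decreases at rate at least $1$.
\end{proof}

Once the principal curvatures are bounded from below, the ambient curvature can be absorbed by a term of lower order, as in \cite{H86}. Our treatment of the gradient terms follows \cite{A07}.

\begin{lemma}\label{null}
There is a constant $C_0$, depending only on $n$, with the following property. Let $\eps>0$ and $P=h-(\eps F+\frac12)g$. If $P>0$ on an interval $[t_1,t_0)$ and $P$ has a null vector at $(p_0,t_0)$, then $F(p_0,t_0)\le C_0$.
\end{lemma}

\begin{proof}
We compute at $(p_0,t_0)$ in a frame that diagonalizes $h$. Here $C$ depends only on $n$. Put $B=\nabla_1h$. Then
\begin{equation}\label{nullrel}
\la_1=\eps F+\tfrac12,\qquad B_{11}=\eps\nabla_1F=\eps\sum_iF_iB_{ii}.
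\end{equation}
Extend $e_1$ to a local field $Z$ with $\nabla_iZ=-\sum_{j\ge2}\la_j^{-1}(\nabla_ih_{1j})e_j$ at $(p_0,t_0)$. Using $P\le h$, Lemma \ref{evo} and Lemma \ref{speed} (iv), we get
\begin{align}
0&\ge(\partial_t-\LL)\big(P(Z,Z)\big)\notag\\
&\ge(\nabla_t-\LL)P_{11}+2\sum_i\sum_{j\ge2}\frac{F_i}{\la_j}(\nabla_ih_{1j})^2\notag\\
&\ge\frac12F^2-CF+\ddot F(B,B)+2\sum_i\sum_{j\ge2}\frac{F_i}{\la_j}(\nabla_ih_{1j})^2.\label{Pineq}
\end{align}
Let $\kappa=B_{11}/\la_1$. By homogeneity, $\sum_jF_{ij}\la_j=0$. Apply Lemma \ref{speed} (i) to $y_i=B_{ii}-\kappa\la_i$ and use \eqref{nullrel}. This gives
\[ \sum_{i,j}F_{ij}B_{ii}B_{jj}\ge-\sum_{i\ge2}\frac{F_i}{\la_i}B_{ii}^2+\kappa^2\Big(\frac{2\la_1}{\eps}-F-F_1\la_1\Big). \]
The last term is nonnegative, since $\la_1/\eps\ge F\ge F_1\la_1$. By \eqref{ddF} and Lemma \ref{speed} (ii),
\[ \ddot F(B,B)\ge-2\sum_{j\ge2}\frac{F_1}{\la_j}B_{1j}^2-\sum_{i,j\ge2}\frac{F_i}{\la_j}B_{ij}^2 . \]
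We have $\nabla_1h_{1j}=B_{1j}$. The Codazzi equation gives $|\nabla_ih_{1j}-B_{ij}|\le C$, and hence $2(\nabla_ih_{1j})^2\ge B_{ij}^2-C$. As $\la_j\ge1$, the sum of the last two terms of \eqref{Pineq} is at least $-C\sum_iF_i\ge-CF$. Therefore $F^2\le CF$.
\end{proof}

\begin{theorem}\label{pinch}
There are positive constants $\eps$ and $C_1$ such that on $[0,T)$
\[ \eps F\le\la_1\le\la_n\le C_1F . \]
\end{theorem}

\begin{proof}
Choose $\eps$ so small that $1/(2\eps)$ exceeds both $C_0$ and $\max_{M_0}F$. Then $P>0$ at $t=0$. At a first null vector of $P$ we would have $\eps F+\frac12=\la_1\ge1$, and so $F>C_0$. This contradicts Lemma \ref{null}. Hence $\la_1\ge\eps F$ and $\sum_iF_i\le1/\eps$.

If $F$ is convex, then $H\le nF$ by symmetry, and we are done. If $F$ is concave, Lemma \ref{evo} gives
\[ (\partial_t-\LL)H\le\Big(\sum_kF_k\la_k^2+\frac C\eps\Big)H,\qquad(\partial_t-\LL)F\ge\Big(\sum_kF_k\la_k^2-\frac4\eps\Big)F . \]
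By the maximum principle, $\max_{M_t}H/F$ grows at most exponentially. Since $T$ is finite, it is bounded.
\end{proof}

\section{Convergence}

We first record the regularity that follows from Theorem \ref{pinch}. The vector $(\la_1,\dots,\la_n)/F$ stays in a compact subset of $\Gamma_+$, so $\LL$ is uniformly elliptic. On a time interval where $F$ is bounded, the hypersurfaces are locally graphs over balls of a fixed radius, with uniform $C^2$ bounds. The Krylov--Safonov Harnack inequality then applies to the linear equation for $F$ in Lemma \ref{evo} (i). Where $F$ is also bounded away from zero, Krylov's estimate for convex or concave equations and the Schauder estimates give interior bounds for all derivatives of $h$. We refer to \cite{Lieb} for these estimates. They hold uniformly when the ambient metric is multiplied by a large constant.

Let $F_{\max}(t)$ and $F_{\min}(t)$ be the extreme values of $F$ on $M_t$, and put
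\[ \Lambda(t)=\max_{s\le t}F_{\max}(s). \]
If $\Lambda$ were bounded, then by Corollary \ref{finite} and the estimates above the solution would extend past $T$. Hence $\Lambda(t)\to\infty$ as $t\to T$. Lemma \ref{evo} (i), Theorem \ref{pinch} and the maximum principle give, for $0\le s\le t<T$,
\begin{equation}\label{ode}
F_{\max}(t)^{-2}\ge F_{\max}(s)^{-2}-2C_1(t-s),\qquad F_{\min}(t)\ge e^{-4T/\eps}F_{\min}(s).
\end{equation}

To compare the speed at different points we use the following theorem of Hamilton \cite{Ham}. By \cite{Sack}, a hypersurface as in its statement bounds a convex region.

\begin{theorem}[Hamilton]\label{hamilton}
A smooth complete connected hypersurface of $\mathbb R^{n+1}$, $n\ge2$, with $h\ge cHg>0$ for some constant $c>0$ is compact.
\end{theorem}

\begin{lemma}\label{harnack}
There is a constant $C_2$ such that $\Lambda(t)\le C_2F_{\min}(t)$ on $[0,T)$.
\end{lemma}

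\begin{proof}
Suppose that $\Lambda_k/F_{\min}(t_k)\to\infty$, where $\Lambda_k=\Lambda(t_k)$. Then $\Lambda_k\to\infty$. Let $s_k$ be the first time at which $F_{\max}=\Lambda_k/2$, and let this value be attained at $p_k$. By \eqref{ode}, $t_k-s_k\ge c\Lambda_k^{-2}$ with $c=3/(2C_1)$.

Rescale lengths by $\Lambda_k$ and time by $\Lambda_k^2$, taking $s_k$ as the origin of time. The rescaled flows satisfy $F\le1$ on $[-1,c]$ and $F(p_k,0)=\frac12$. By the Harnack inequality, for each $R$ the speed has a positive lower bound, independent of $k$, on the intrinsic ball $B_R(p_k)$ during $[c/2,c]$. So a subsequence of the time $c$ slices converges smoothly, in the pointed sense, to a complete hypersurface of $\mathbb R^{n+1}$ with $F>0$. By Theorems \ref{pinch} and \ref{hamilton}, the limit is compact.

Since $M$ is connected, the convergence is global. Hence $F_{\min}(s_k+c\Lambda_k^{-2})\ge c'\Lambda_k$ along the subsequence, for some $c'>0$. By \eqref{ode}, $F_{\min}(t_k)\ge e^{-4T/\eps}c'\Lambda_k$, which is a contradiction.
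\end{proof}

\begin{corollary}\label{compact}
We have $F_{\min}(t)\to\infty$ as $t\to T$. For every sequence $t_k\to T$, a subsequence of the hypersurfaces $M_{t_k}$, rescaled by $\Lambda(t_k)$, converges smoothly to a closed strictly convex hypersurface of $\mathbb R^{n+1}$.
\end{corollary}

\begin{proof}
The first assertion follows from Lemma \ref{harnack}. By that lemma and \eqref{ode}, the rescaled speed lies between two positive constants during the rescaled time interval $[-1,0]$. By Theorem \ref{pinch}, so do the principal curvatures. The interior estimates give a smooth limit, which is compact by Myers' theorem.
\end{proof}

\begin{lemma}\label{round}
As $t\to T$, we have $\la_i/F\to1$ uniformly for each $i$, and $F_{\max}/F_{\min}\to1$.
\end{lemma}

\begin{proof}
Fix $0<\theta<\theta'<1$. Let $\Sigma$ be a limit given by Corollary \ref{compact}, along times $t_k$. By Lemma \ref{speed} (v), Theorem \ref{euclid} applies to $\Sigma$. So the Euclidean flow of $\Sigma$ satisfies $\la_1>\theta'F$ at some time $\tau$ before its extinction.

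The rescaled ambient metrics converge smoothly to the Euclidean metric, and solutions of a strictly parabolic equation depend continuously on the data and the coefficients. Hence, for large $k$, the time $t_k'=t_k+\tau\Lambda(t_k)^{-2}$ is less than $T$, and $\la_1>\theta'F$ on $M_{t_k'}$. Since $F_{\min}\to\infty$, we may take $k$ so large that $\la_1>\theta F+\frac12$ at time $t_k'$ and $F>C_0$ on $[t_k',T)$. Lemma \ref{null}, with $\theta$ in place of $\eps$, shows that $\la_1>\theta F$ on $[t_k',T)$.

Thus $\la_1/F\to1$. By Theorem \ref{pinch} and the strict monotonicity of $F$, we get $\la_i/F\to1$ for every $i$. Every limit in Corollary \ref{compact} is therefore a round sphere, and so $F_{\max}/F_{\min}\to1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
In view of Theorem \ref{preserve} and Corollary \ref{finite}, only the convergence remains to be proved. Put $r(t)=\sqrt{2(T-t)}$. By Lemmas \ref{evo} and \ref{round},
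\[ (\partial_t-\LL)F=(1+o(1))F^3 . \]
Applying the maximum principle and integrating up to $T$, we obtain $rF_{\max}\ge1-o(1)$ and $rF_{\min}\le1+o(1)$. Lemma \ref{round} then gives $rF\to1$ uniformly.

It follows that each point travels a distance at most $(1+o(1))r(t)$ during $[t,T)$. The diameter of $M_t$ tends to zero by Corollary \ref{compact}. So $M_t$ shrinks to a point $o$, and $r(t)^{-1}\exp_o^{-1}(M_t)$ lies in the ball of radius $1+o(1)$ about the origin. By Corollary \ref{compact} and Lemma \ref{round}, along any sequence of times tending to $T$ these hypersurfaces subconverge smoothly to a sphere of radius one. This sphere lies in the closed unit ball, so it is the unit sphere. The proof is complete.
\end{proof}

\section{Final remarks}

We first construct the hypersurface announced in the Introduction. It is a long dumbbell whose neck is thick, but much thinner than its ends.

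\begin{proof}[Construction of the Example]
Let $\gamma$ be a unit speed geodesic and $\rho$ the distance to $\gamma$. Let $s$ be the function on $\XX$ for which $\gamma(s)$ is the nearest point of $\gamma$. The function $\rho^2$ is smooth and convex. It is at most the squared distance to $\gamma(s_0)$, with equality on $\{s=s_0\}$. Hence $\bn^2\rho^2\ge2$ on unit vectors tangent to the level sets of $s$. Consequently the trace of $\bn^2\rho^2$ on any hyperplane is at least $2(n-1)\ge n$.

Choose $r$ with $\tanh(r-1)\ge\theta$, and put $t_1=2(r+1)^2$ and $R=3t_1+4$. The geodesic symmetry at $\gamma(s_0)$ changes the sign of $s-s_0$, so $\bn^2s=0$ along $\gamma$. By invariance under the transvections along $\gamma$, we have
\begin{equation}\label{s}
c\le|\bn s|\le1,\qquad|\bn^2s|\le C\rho\qquad\text{on }\{\rho\le R+r\}.
\end{equation}
Also $\bn s\perp\bn\rho^2$.

Fix a smooth even function $f\le R^2$ with $f=1$ on $[0,\frac12]$, $f=R^2$ on $[1,2]$, $f>0$ on $[0,3)$, $f<0$ on $(3,\infty)$ and $f'(3)<0$. For large $L$, let
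\[ \Sigma=\{\rho^2=f(s/L)\}. \]
By \eqref{s}, on $\Sigma$ we have
\[ \big|\bn\big(\rho^2-f(s/L)\big)\big|\ge c\,(\rho+L^{-1}),\qquad\big|\bn^2f(s/L)\big|\le CL^{-1}(\rho+L^{-1}), \]
with constants independent of $L$. So $\Sigma$ is a smooth closed connected hypersurface with $h\ge-CL^{-1}g\ge-\frac12U$.

Along the outer normal geodesics, $U$ is parallel, and the second fundamental forms of the parallel hypersurfaces satisfy $h'=U^2-h^2$. By Riccati comparison, the parallel hypersurface $M_0$ at distance $r$ is immersed and satisfies
\[ h\ge U\tanh(rU-1)\ge\theta U . \]
A closed connected hypersurface with $h>0$ in a Hadamard manifold of dimension at least three is embedded and bounds a convex body \cite{Alex}. This applies to $M_0$.

The hypersurface $M_0$ lies in $\{\rho\le R+r\}$. If $L$ is large, then $\rho=r+1$ on $M_0\cap\{|s|\le L/4\}$. Moreover $M_0$ contains the tubes $\{\rho=R+r,\ L\le|s|\le2L\}$, so by convexity it encloses the balls of radius $R$ about $\gamma(\pm3L/2)$.

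Let $M_t$ be the flow with speed $H/n$, continued for as long as it is smooth. It remains embedded and stays in $\{\rho\le R+r\}$. Geodesic spheres of radius at least $1$ have $H/n<3$. Hence $M_t$ encloses the unit balls about $\gamma(\pm3L/2)$ for $t<\min\{T,t_1+1\}$.

Take a smooth function $0\le\chi\le1$ with $\chi(0)=0$ and $\chi=1$ outside $[-\frac14,\frac14]$. Set
\[ \psi=\rho^2+\frac t2-(R+r)^2\chi(s/L). \]
For large $L$ we have $(\partial_t-\frac1n\Delta)\psi\le-\frac12+C/L\le0$, and $\psi\le(r+1)^2$ on $M_0$. So $M_t$ does not meet $\{s=0\}$ for $t>t_1$. But a connected hypersurface that encloses both balls must meet this set. Therefore $T\le t_1$, and $M_t$ encloses both balls up to the singular time.
\end{proof}

Theorem \ref{preserve} needs no homogeneity. It shows, for instance, that horoconvexity is preserved by the flows with speed $\sigma_k^\alpha$ for all $1\le k\le n$ and all $\alpha>0$, including the Gauss curvature flow.

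Condition (F2) is stronger than the inverse concavity in Theorem \ref{euclid}, and it excludes speeds such as the harmonic mean curvature. We do not know whether the Main Theorem holds for those speeds in the complex, quaternionic and octonionic cases.

\end{document}
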